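\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\let\leq\leqslant
\let\geq\geqslant
\let\setminus\smallsetminus
\let\epsilon\varepsilon

\begin{document}

\title{Quota games and the Neighborhood Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every large $k$ we construct a $k$-uniform hypergraph of maximum degree at most $(2-\epsilon)^k$ on which Maker wins the Maker--Breaker game, where $\epsilon>0$ is an absolute constant.
The best earlier constructions have degree of order $2^k/k$, which is also the order of the bound under which the Local Lemma guarantees two-colorability.
Thus the Erd\H{o}s--Selfridge criterion has no local version with the same exponential rate, and Beck's Neighborhood Conjecture is false even after weakening it by an arbitrary polynomial factor.
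The proof uses auxiliary games in which Maker needs only a prescribed majority of a winning set.
\end{abstract}

\maketitle

\section{Introduction}

We ask whether, in a game played on a uniform hypergraph, a bound on the number of edges can be traded for a bound on the degree.
This section states the question and our answer, first for Maker--Breaker games and then for two-coloring.
Section~\ref{sec:quota} reduces the problem to quota games and describes the one that we use.
Section~\ref{sec:main} contains the strategy for Maker and the estimate of the degree.
We write $[n]$ for $\{1,\ldots,n\}$ and $\ln$ for the natural logarithm.

\subsection{Maker--Breaker games}

In the \emph{Maker--Breaker game} on a finite hypergraph, two players take turns claiming one free vertex, and Maker starts.
Maker wins if he claims all vertices of some edge.
Breaker wins if the free vertices run out before that happens.
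Erd\H{o}s and Selfridge~\cite{ES73} proved that Breaker wins on every $k$-uniform hypergraph with fewer than $2^{k-1}$ edges.
Under the same assumption, the expected number of monochromatic edges in a random two-coloring is less than one.

For colorings, the global assumption can be replaced with a local one.
By the Local Lemma of Erd\H{o}s and Lov\'asz~\cite{EL75}, a $k$-uniform hypergraph in which every edge meets at most $2^{k-3}$ other edges is $2$-colorable.
Beck's \emph{Neighborhood Conjecture}~\cite[Open Problem~9.1]{Beck08}, one of the central problems on positional games, predicts that the same is possible for the game.
Its strongest form says that Breaker wins whenever every edge meets fewer than $2^{k-1}$ others.
Beck also listed a sequence of weaker forms.
Let $D(k)$ be the least maximum degree of a $k$-uniform hypergraph on which Maker wins.
Three of these forms assert that, for all large $k$,
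\begin{itemize}
\item[(N1)] $D(k)\geq c\cdot 2^k/k$ for some constant $c>0$;
\item[(N2)] $D(k)\geq k^{-c}\cdot 2^k$ for some constant $c$;
\item[(N3)] $D(k)\geq c^k$ for some constant $c>1$.
\end{itemize}

Gebauer~\cite{Geb12} disproved the strongest form.
Her bounds were improved by Gebauer, Szab\'o and Tardos~\cite{GST16} to
\[
  D(k)\leq(1+o(1))\,\frac{2^k}{ek},
\]
which is, to our knowledge, the best upper bound so far.
It is consistent with (N1).
In these constructions Maker wins by a pairing strategy.
Such a strategy corresponds to an unsatisfiable formula, so the Local Lemma prevents it from succeeding when the degree is much smaller than $2^k/k$.
We show that general strategies succeed at an exponentially smaller degree.

\begin{theorem}\label{thm:main}
For all sufficiently large $k$,
\[
  D(k)\leq(2-10^{-9})^k.
\]
\end{theorem}

An edge of a $k$-uniform hypergraph of maximum degree $d$ meets fewer than $kd$ other edges.
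Moreover, on two disjoint copies of a hypergraph that he wins on, Maker wins also as the second player.
This gives the following corollary.

\begin{corollary}
For every constant $c$ and all sufficiently large $k$, there is a $k$-uniform hypergraph in which every edge meets fewer than $k^{-c}\cdot2^k$ other edges and on which Maker wins, whoever starts.
In particular, \textup{(N1)} and \textup{(N2)} are false.
\end{corollary}

Theorem~\ref{thm:main} does not decide (N3), but it shows that the constant there cannot be taken arbitrarily close to $2$.

\subsection{Coloring uniform hypergraphs against an adversary}

The bound $2^{k-1}$ also appears in on-line two-coloring, where an adversary reveals the vertices of a $k$-uniform hypergraph one at a time and each must be colored at once.
The weight function of Erd\H{o}s and Selfridge produces a proper coloring if there are fewer than $2^{k-1}$ edges.
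Duraj, Gutowski and Kozik~\cite{DGK16} used chip games to prove that this is optimal up to a constant factor.
Here a bound on the degree does not help at all: Aslam and Dhagat~\cite{AD93} showed that the adversary can win with maximum degree $2$.

That adversary builds the hypergraph in response to the coloring, so his success says nothing about a hypergraph that is fixed before the game.
Theorem~\ref{thm:main} shows that the Local Lemma bound can be beaten on a fixed hypergraph too.
Suppose that Spoiler and Colorer take turns choosing an uncolored vertex and coloring it $0$ or $1$.
Spoiler starts, and he wins if some edge becomes monochromatic.
He can follow a strategy of Maker, using only color $0$ and regarding every move of Colorer as a move of Breaker.

\begin{corollary}
For all sufficiently large $k$, Spoiler wins on some $k$-uniform hypergraph of maximum degree at most $(2-10^{-9})^k$, although every such hypergraph is $2$-colorable.
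\end{corollary}

\section{Quota games}\label{sec:quota}

It is easier to design a strategy when Maker is not required to claim a whole set.
We first show that this relaxation costs only a polynomial factor in the degree.

\subsection{General quota game}

A \emph{quota game} is given by a finite board $X$, a family $\mathcal S$ of subsets of $X$, and, for every $S\in\mathcal S$, an integer \emph{quota} $a_S$ with $|S|/2<a_S\leq|S|$.
Maker and Breaker take turns claiming free elements of $X$, with Maker starting, until none is left.
Maker wins if he owns at least $a_S$ elements of some $S\in\mathcal S$.
The \emph{margin} and the \emph{weight} of $S$ are
\[
  r_S=2a_S-|S|
  \qquad\text{and}\qquad
  w(S)=\binom{|S|}{a_S}2^{-|S|}.
\]
The \emph{load} of the game is $\max_{x\in X}\sum_{S\ni x}w(S)$.
If all sets have size $k$ and quota $k$, we get the usual game on a $k$-uniform hypergraph, and the load is its maximum degree divided by $2^k$.

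\subsection{Quota game -- Maker--Breaker game}

The next proof combines two standard devices.
One is a random covering of the kind used by Erd\H{o}s~\cite{Erd64} for hypergraphs that are not $2$-colorable.
The other is to lengthen edges with pairs of new vertices, on which Maker plays a pairing strategy.

\begin{proposition}\label{prop:reduction}
Suppose that Maker wins a quota game with load $\lambda$ in which all sets have size at most $N$ and margin at most $k$.
Then
\[
  D(k)\leq(N+1)^2\,\lambda\cdot2^k.
\]
\end{proposition}

\begin{proof}
Fix $S\in\mathcal S$ and write $n=|S|$, $a=a_S$, $r=r_S$ and $c=n-a$.
Then $a-r=c$ and $n-r=2c$.
A uniformly random $r$-subset of $S$ lies in a given $a$-subset with probability
\[
  \pi=\frac{\binom ar}{\binom nr}=\frac{\binom{2c}{c}}{\binom na}
  \geq\frac{2^{n-r}}{(n+1)\binom na}=\frac{2^{-r}}{(n+1)\,w(S)},
\]
where we used $\binom{2c}c\geq 4^c/(2c+1)$.
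Draw $\lceil n/\pi\rceil$ such $r$-subsets independently.
A given $a$-subset contains none of them with probability at most $e^{-n}$, and there are at most $2^n$ subsets to consider.
Hence there is a family $\mathcal C_S$ of $r$-subsets of $S$ such that every $a$-subset of $S$ contains a member of $\mathcal C_S$, and
\[
  |\mathcal C_S|\leq\frac{n+1}{\pi}\leq(N+1)^2\,w(S)\cdot2^r.
\]

Now add $k-r$ disjoint pairs of new vertices, used only for $S$.
An \emph{edge of $S$} consists of a member of $\mathcal C_S$ and one vertex from each of these pairs.
It has $k$ vertices, and $S$ has at most $(N+1)^2\,w(S)\cdot 2^k$ edges.
Do this for every $S\in\mathcal S$, and let $H$ be the hypergraph formed by all these edges.
An element $x\in X$ lies only in edges of the sets $S$ that contain $x$, and a new vertex lies only in edges of a single set.
So the maximum degree of $H$ is at most $(N+1)^2\,\lambda\cdot2^k$.

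Maker plays on $H$ as follows.
If Breaker has just claimed a new vertex whose partner is free, Maker claims the partner.
Otherwise he makes the next move of his winning strategy on $X$, or an arbitrary move if $X$ is exhausted.
The moves made on $X$ then form a play of the quota game, so Maker meets the quota of some $S$ and owns a member of $\mathcal C_S$.
He also gets at least one vertex from every pair.
Therefore he owns an edge of $S$.
\end{proof}

\subsection{Rows and crosses}

It remains to find a quota game that Maker wins and whose load is exponentially small in the size of its sets.
Let $T$ be a positive multiple of $1000$, and put
\[
  J=200,\qquad L=100\,T,\qquad h=0.006\,T.
\]
Note that $L$ and $h$ are even integers.
Let $Z_T=2L^2$ and, for $t=T,\ldots,1$, let $Z_{t-1}$ be the least even integer not smaller than $1.05\,Z_t$.
Since $Z_{t-1}\leq1.05\,Z_t+2$, we have $Z_{t-1}+40\leq1.05\,(Z_t+40)$.
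Consequently,
\begin{equation}\label{eq:Z}
  1.05\,Z_t\leq Z_{t-1}\leq2Z_t
  \qquad\text{and}\qquad
  Z_0\leq3L^2\cdot1.05^T.
\end{equation}

The board of the game $Q_T$ has $J$ \emph{sides}.
Side $j$ has one \emph{block} for every tuple $(A_i)_{i\in[J]\setminus\{j\}}$ of $T$-element subsets of $[L]$.
Every block consists of $Z_0$ \emph{rows}, and every row consists of $L$ \emph{cells}, one at each \emph{position} in $[L]$.
All rows are pairwise disjoint, and the cells are the elements of the board.
There are two kinds of winning sets.
\smallskip

\noindent\textbf{Rows:}
Every row is a winning set.
It has size $L$, quota $(L+h)/2$ and margin $h$.
\smallskip

\noindent\textbf{Crosses:}
Choose $T$-element subsets $A_1,\ldots,A_J$ of $[L]$.
On each side $j$, choose one row in the block indexed by $(A_i)_{i\neq j}$, and take the cells of this row at the positions in $A_j$.
The set of all cells taken is a \emph{cross}.
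Every cross is a winning set.
It has size $JT=200\,T$, quota $0.7\,JT=140\,T$ and margin $80\,T$.
\smallskip

Thus a block on side $j$ determines all the sets $A_i$ except $A_j$.
This is the number-on-the-forehead arrangement of Chandra, Furst and Lipton~\cite{CFL83}.
Its purpose here is to keep the number of crosses through a cell small.

\section{Main results}\label{sec:main}

\subsection{Strategy for Maker}

The two kinds of winning sets put conflicting demands on Breaker.
To protect the rows, he has to answer most moves in the row in which they were made.
But such answers do little to protect the crosses.
We first verify the latter in a simplified game.
This is not needed for Theorem~\ref{thm:main}, but it shows the idea.

\begin{proposition}\label{prop:warmup}
If Breaker has to answer every move of Maker in the same row, then Maker can claim at least a $\frac{98}{99}$ fraction of some cross.
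\end{proposition}

\begin{proof}
The game is finite and has perfect information, so it suffices to beat a fixed strategy of Breaker.
Maker uses only the first row of each block and plays $T$ rounds.
In round $t$ he draws, independently for each side $j$, a uniformly random position $x_{j,t}$ not drawn for this side before.
Let $R_j$ be the set of positions drawn so far for side $j$.
In every block $(A_i)_{i\neq j}$ on side $j$ that has $R_i\subseteq A_i$ for all $i\neq j$, he claims the cell at position $x_{j,t}$ if it is free.

The final sets $R_1,\ldots,R_J$ define a cross.
Its row on side $j$ is determined by the draws for the other sides.
Condition on these draws and on the first $t-1$ rounds.
Breaker owns at most $t-1$ cells of this row, and in round $t$ he cannot play there before Maker does.
So Maker misses position $x_{j,t}$ with probability at most $\frac{t-1}{L-t+1}<\frac1{99}$.
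The expected fraction of the cross that he claims is therefore at least $\frac{98}{99}$.
\end{proof}

In the real game Breaker may answer elsewhere, and then some rows get ahead of others.
Maker profits from this by abandoning, in each round, the rows in which he is doing worst.
Concentrating on the sets that the opponent has neglected is a familiar tactic from the box game of Chv\'atal and Erd\H{o}s~\cite{CE78}.

\begin{proposition}\label{prop:strategy}
Maker has a winning strategy in $Q_T$.
\end{proposition}

\begin{proof}
For a row $\rho$, let $M(\rho)$ and $B(\rho)$ be the numbers of its cells currently owned by Maker and by Breaker.
The \emph{lead} of $\rho$ is $M(\rho)-B(\rho)$, and its \emph{score} is
\[
  M(\rho)-B(\rho)+\tfrac15M(\rho).
\]
Maker plays $T$ rounds, each of which starts and ends on his turn.
He maintains sets of positions $R_1,\ldots,R_J$, which are initially empty.
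The block $(A_i)_{i\neq j}$ on side $j$ is \emph{live} if $R_i\subseteq A_i$ for all $i\neq j$.
He also maintains a set of \emph{active} rows.
Initially all rows are active, and a row that is deactivated stays inactive.
After $t$ rounds the following invariants hold.
\smallskip

\noindent\textbf{Position Invariant:}
\emph{Every $R_j$ has $t$ elements, and all cells of Maker on side $j$ have positions in $R_j$.}
\smallskip

\noindent\textbf{Size Invariant:}
\emph{Every live block has exactly $Z_t$ active rows, and the other blocks have none.}
\smallskip

\noindent\textbf{Score Invariant:}
\emph{The average score of the active rows is at least $0.146\,t$.}
\smallskip

All three are true for $t=0$.
By the Position Invariant, Maker owns at most $T$ cells in any row.
Hence the board is not exhausted during the $T$ rounds, and all scores lie between $-L$ and $\frac65T$.

Suppose that the invariants hold after $t-1$ rounds, where $1\leq t\leq T$, and let $\sigma_0\geq0$ be the average score of the active rows at this moment.
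The average of $B(\rho)$ over these rows equals $\frac65$ times the average of $M(\rho)$, minus $\sigma_0$.
So it is at most $\frac65T$.
Round $t$ has four steps, and cells are claimed only in the third.
\smallskip

\noindent\textbf{Choose:}
For every side $j$, Maker chooses a position $x_j\in[L]\setminus R_j$ and adds it to $R_j$.
He deactivates all rows in blocks that are no longer live.
The \emph{target} of an active row on side $j$ is its cell at position $x_j$.
By the Position Invariant, it is either free or owned by Breaker.
In the latter case we call the row \emph{spoiled}.
Let $\sigma_1$ be the average score of the rows that are still active, and let $p$ be the fraction of them that are spoiled.
We claim that the positions can be chosen so that
\begin{equation}\label{eq:choose}
  \sigma_1-\tfrac3{10}\,p\geq\sigma_0-\tfrac1{275}.
\end{equation}

To see this, choose $x_1,\ldots,x_J$ independently and uniformly at random.
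Every active row stays active with the same probability
\[
  q=\Bigl(\frac{T-t+1}{L-t+1}\Bigr)^{J-1}.
\]
The number of live blocks changes from $J\binom{L-t+1}{T-t+1}^{J-1}$ to $J\binom{L-t}{T-t}^{J-1}$, so for every outcome exactly a $q$ fraction of the active rows stays active.
Therefore the expected value of $\sigma_1$ is $\sigma_0$.
Whether a row $\rho$ on side $j$ stays active depends only on the positions $x_i$ with $i\neq j$.
Given that it does, it is spoiled with probability at most $B(\rho)/(L-t+1)\leq B(\rho)/(99\,T)$.
Therefore the expected value of $p$ is at most $\frac65\cdot\frac1{99}$.
Since $\frac3{10}\cdot\frac65\cdot\frac1{99}=\frac1{275}$, some outcome satisfies~\eqref{eq:choose}, and Maker uses it.
\smallskip

\noindent\textbf{Match:}
In every live block, Maker sorts the $Z_{t-1}$ active rows by score and pairs the first with the second, the third with the fourth, and so on.
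The \emph{gap} of a pair is the absolute difference between the current scores of its two rows.
The gaps in one block sum to at most $L+\frac65T\leq2L$, and the block has $Z_{t-1}/2\geq L^2$ pairs.
So the average gap is now at most $2/L$.
\smallskip

\noindent\textbf{Claim:}
As long as some target is free on his turn, Maker claims a free target and Breaker replies.
If Breaker has just claimed the target of one row of a pair and the target of the other row is free, Maker claims that one.
Otherwise he claims any free target.
In this way he gets at least one target in every pair that has no spoiled row.

Consider a pair of rows $\rho,\rho'$, and let $s$ be the number of spoiled rows in it.
Let $u,u'\in\{0,1\}$ be the numbers of cells that Maker claims in $\rho$ and $\rho'$ during this step.
Let $\Delta\leq u$ and $\Delta'\leq u'$ be the changes of their leads.
Their scores change by $\Delta+\frac15u$ and $\Delta'+\frac15u'$, and we let $d$ be the absolute difference between these two numbers.
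We show that
\begin{equation}\label{eq:pair}
  u+u'\geq\tfrac32+\tfrac14(\Delta+\Delta')-\tfrac14\,d-\tfrac32\,s.
\end{equation}

\textbf{Case 1.} $s\geq1$.
The right-hand side is at most $\frac14(\Delta+\Delta')\leq\frac14(u+u')$.

\textbf{Case 2.} $s=0$ and Maker gets both targets.
The left-hand side is $2$, and the right-hand side is at most $\frac32+\frac14\cdot2=2$.

\textbf{Case 3.} $s=0$ and Maker gets exactly one target, say $u=1$ and $u'=0$.
The target of $\rho'$ was free at the start of the step and is not free at its end, so Breaker has claimed it.
Hence $\Delta'\leq-1$.
As $d\geq\Delta-\Delta'$, we get $\Delta+\Delta'-d\leq2\Delta'\leq-2$, and the right-hand side is at most $1$.
\smallskip

Let $\bar u$ and $\bar\Delta$ be the averages of $u$ and $\Delta$ over all active rows, and let $\bar d$ be the average of $d$ over all pairs.
Summing~\eqref{eq:pair} over the pairs and dividing by the number of active rows gives
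\[
  \bar u\geq\tfrac34+\tfrac14\,\bar\Delta-\tfrac18\,\bar d-\tfrac32\,p.
\]
The players make equally many moves in this step, and all moves of Maker are in active rows.
Hence $\bar\Delta\geq0$.
Let $g$ be the average gap at the end of the step.
For each pair, $d$ is at most the sum of its gaps before and after the step, so $\bar d\leq g+2/L$.
The average score of the active rows is now $\sigma_2=\sigma_1+\bar\Delta+\frac15\bar u$, and we obtain
\begin{equation}\label{eq:claim}
  \sigma_2\geq\sigma_1+\tfrac3{20}-\tfrac3{10}\,p-\tfrac1{40}\,g-\tfrac1{20L}.
\end{equation}

\noindent\textbf{Prune:}
In every live block, Maker deactivates the $Z_{t-1}-Z_t$ active rows with the lowest scores, breaking ties arbitrarily.
Consider one such block, with average score $\mu$ and average gap $\gamma$ before this step.
Take from each pair a row with the lower score.
These $Z_{t-1}/2$ rows have average score $\mu-\gamma/2$.
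By~\eqref{eq:Z} we have $Z_{t-1}-Z_t\leq Z_{t-1}/2$, so the deactivated rows have average score at most $\mu-\gamma/2$.
Using~\eqref{eq:Z} again, the remaining rows have average score at least
\[
  \mu+\frac{Z_{t-1}-Z_t}{Z_t}\cdot\frac\gamma2\geq\mu+\frac\gamma{40}.
\]
All live blocks have equally many active rows, both before and after this step.
Thus the average score $\sigma_3$ of the active rows at the end of the round satisfies
\begin{equation}\label{eq:prune}
  \sigma_3\geq\sigma_2+\tfrac1{40}\,g.
\end{equation}

The Position and Size Invariants hold after round $t$ by construction.
Combining \eqref{eq:choose}, \eqref{eq:claim} and~\eqref{eq:prune}, and using $L\geq10^5$, we get
\[
  \sigma_3\geq\sigma_0+\tfrac3{20}-\tfrac1{275}-\tfrac1{20L}\geq\sigma_0+0.146,
\]
so the Score Invariant holds as well.

Now consider the position after round $T$, with Maker to move.
Suppose first that some row $\rho$ has lead at least $h$.
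Maker claims free cells of $\rho$ for as long as there are any, and so gets at least half of them.
He ends with at least
\[
  M(\rho)+\frac{L-M(\rho)-B(\rho)}2\geq\frac{L+h}2
\]
cells of $\rho$, which meets its quota.

Suppose instead that all leads are smaller than $h=0.006\,T$.
By the Score Invariant, the average of $M(\rho)$ over the active rows exceeds $5\,(0.146-0.006)\,T=0.7\,T$.
Every $R_j$ now has $T$ elements, so side $j$ has exactly one live block, namely $(R_i)_{i\neq j}$.
Choose in it an active row $\rho_j$ with the largest value of $M$.
The live blocks have equally many active rows, and hence $\sum_jM(\rho_j)>0.7\,JT$.
By the Position Invariant, all cells of Maker in these rows belong to the cross given by the sets $R_1,\ldots,R_J$ and the rows $\rho_1,\ldots,\rho_J$.
So he has already met the quota of this cross.
\end{proof}

\subsection{Degree bound}

\begin{proposition}\label{prop:load}
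For all sufficiently large $T$, the load of $Q_T$ is at most
\[
  2\exp(-1.8\cdot10^{-7}\,T).
\]
\end{proposition}

\begin{proof}
For $0<\alpha<1$, put $I(\alpha)=\alpha\ln(2\alpha)+(1-\alpha)\ln(2(1-\alpha))$.
If $\alpha n$ is an integer, then $\binom n{\alpha n}\alpha^{\alpha n}(1-\alpha)^{(1-\alpha)n}\leq1$.
Hence a set of size $n$ with quota $\alpha n$ has weight at most $e^{-nI(\alpha)}$.
Since $I(\frac12)=I'(\frac12)=0$ and $I''\geq4$, we have $I(\alpha)\geq2(\alpha-\frac12)^2$.

Every cell lies in exactly one row.
For a row, $\alpha-\frac12=h/(2L)$, so its weight is at most
\[
  \exp\Bigl(-\frac{h^2}{2L}\Bigr)=\exp(-1.8\cdot10^{-7}\,T).
\]

For a cross, $\alpha=0.7$.
As $I(0.7)>0.082$, its weight is at most $e^{-16.4\,T}$.
A cell on side $j$ determines the row on side $j$ and all sets $A_i$ with $i\neq j$ of any cross that contains it.
It remains to choose $A_j$ and one row on each of the other sides.
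By~\eqref{eq:Z}, the number of crosses through the cell is therefore at most
\[
  \binom LT Z_0^{J-1}\leq(100e)^T\,(3L^2)^{199}\,1.05^{199\,T}\leq(3L^2)^{199}\,e^{5.7\,T+9.95\,T}.
\]
Their total weight is at most $(3L^2)^{199}\,e^{-0.75\,T}$.
For large $T$ this is smaller than $\exp(-1.8\cdot10^{-7}\,T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a large $k$, let $T$ be the largest multiple of $1000$ with $80\,T\leq k$.
All winning sets of $Q_T$ have size at most $200\,T$ and margin at most $80\,T\leq k$.
By Propositions~\ref{prop:reduction}, \ref{prop:strategy} and~\ref{prop:load},
\begin{align*}
  D(k)&\leq2\,(200\,T+1)^2\exp(-1.8\cdot10^{-7}\,T)\cdot2^k\\
      &=2^k\exp\bigl(-2.25\cdot10^{-9}\,k+O(\ln k)\bigr).
\end{align*}
Since $2\exp(-2.25\cdot10^{-9})<2-4\cdot10^{-9}$, this is at most $(2-10^{-9})^k$ for large $k$.
\end{proof}

The constants above were chosen to keep the calculations short, and we expect that $\limsup_{k\to\infty}D(k)^{1/k}$ is considerably smaller than our bound.
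It would be interesting to determine it.
The edges in our construction overlap heavily, so it gives no information about \emph{almost disjoint} hypergraphs, in which two edges share at most one vertex.
For these, Beck~\cite{Beck08} posed the same questions separately.

\begin{thebibliography}{99}

\bibitem{AD93}
J.~A. Aslam and A.~Dhagat.
On-line algorithms for 2-coloring hypergraphs via chip games.
\emph{Theoret. Comput. Sci.}, 112(2):355--369, 1993.

\bibitem{Beck08}
J.~Beck.
\emph{Combinatorial Games: Tic-Tac-Toe Theory}.
Cambridge University Press, 2008.

\bibitem{CFL83}
A.~K. Chandra, M.~L. Furst, and R.~J. Lipton.
Multi-party protocols.
In \emph{Proc. 15th ACM Symposium on Theory of Computing}, pages 94--99, 1983.

\bibitem{CE78}
V.~Chv\'atal and P.~Erd\H{o}s.
Biased positional games.
\emph{Ann. Discrete Math.}, 2:221--229, 1978.

\bibitem{DGK16}
L.~Duraj, G.~Gutowski, and J.~Kozik.
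Chip games and paintability.
\emph{Electron. J. Combin.}, 23(3), 2016. arXiv:1506.01148.

\bibitem{Erd64}
P.~Erd\H{o}s.
On a combinatorial problem. II.
\emph{Acta Math. Acad. Sci. Hungar.}, 15:445--447, 1964.

\bibitem{EL75}
P.~Erd\H{o}s and L.~Lov\'asz.
Problems and results on 3-chromatic hypergraphs and some related questions.
In \emph{Infinite and Finite Sets}, volume~II, pages 609--627. North-Holland, 1975.

\bibitem{ES73}
P.~Erd\H{o}s and J.~L. Selfridge.
On a combinatorial game.
\emph{J. Combin. Theory Ser. A}, 14:298--301, 1973.

\bibitem{Geb12}
H.~Gebauer.
Disproof of the Neighborhood Conjecture with implications to SAT.
\emph{Combinatorica}, 32(5):573--587, 2012.

\bibitem{GST16}
H.~Gebauer, T.~Szab\'o, and G.~Tardos.
The Local Lemma is asymptotically tight for SAT.
\emph{J. ACM}, 63(5), Article~43, 2016. arXiv:1006.0744.

\end{thebibliography}

\end{document}
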